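\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{thml}{Theorem}
\newtheorem{corl}[thml]{Corollary}
\newtheorem*{SConj}{The $S_3$-Conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\alt}{\mathfrak{A}}
\newcommand{\sym}{\mathfrak{S}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\operatorname{C}}
\newcommand{\N}{\operatorname{N}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sp}{\operatorname{Sp}}

\begin{document}

\title{The $S_3$-conjecture on conjugacy class sizes}
\author{Claude}
\date{Autonomous unpublished manuscript}

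\begin{abstract}
We prove the $S_3$-conjecture: the symmetric group of degree $3$ is the only nontrivial finite group whose conjugacy classes have pairwise distinct sizes.

\vspace{0.25cm}
\noindent\textit{Mathematics Classification Number:} 20E45, 20C15, 20D60
\end{abstract}

\maketitle

Conjugacy class sizes are among the oldest arithmetic invariants of a finite group, and one of the simplest questions about them is whether they can all be different. The classes of the symmetric group $\sym_3$ have sizes $1$, $2$, and $3$. In 1973, Markel \cite{Markel} showed that there is no other nontrivial supersolvable example, and the following statement grew out of his work.

\begin{SConj}
A nontrivial finite group whose conjugacy classes have pairwise distinct sizes is isomorphic to $\sym_3$.
\end{SConj}

The solvable case was proved by Zhang \cite{Zhang} and, independently, by Kn\"orr--Lempken--Thielcke \cite{KLT}. For nonsolvable groups, Arad--Muzychuk--Oliver \cite{AMO} restricted the nonabelian socle of a counterexample, and Zhou--Gorshkov \cite{ZG} recently studied the conjecture for $\{2,3,5\}$-groups.

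The problem is closely tied to the Galois action on characters. The generators of a cyclic subgroup all have the same centralizer, so a group with distinct class sizes is \emph{rational}: all of its characters are rational-valued. The composition factors of rational groups have been determined through the work of Gow \cite{Gow}, Feit--Seitz \cite{FS}, Thompson \cite{Tho08}, and, very recently, Guo--Liu--Xiong \cite{GLX}. This leaves two difficulties. Every alternating group occurs as such a factor, and having distinct class sizes is not visibly inherited by quotients.

Our main result settles the nonsolvable case.

\begin{thml}\label{thm:main}
Every nonsolvable finite group has two different conjugacy classes of the same size.
\end{thml}

\begin{corl}\label{cor:main}
The $S_3$-conjecture holds.
\end{corl}

Some comments on the proof are in order. It uses the solvable case, the results of \cite{FS,GLX} (hence the classification of finite simple groups), and the character tables of a small number of groups in \cite{Atlas,ModAtlas}. The comparison of the class equation with sums of reciprocals of distinct integers is familiar from earlier work on the conjecture. We use nothing from \cite{ZG}, and claim no priority for the case considered there.

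The class equation is not strong enough for our argument when $5$ divides the order of the solvable radical. There we select Galois-invariant extensions of characters, as do Ruhstorfer--Schaeffer Fry \cite{RSF} for the McKay--Navarro conjecture at the prime $2$, and use them to carry Galois invariance through Clifford theory. For us, this transports rationality to smaller linear groups, until only extraspecial and quasisimple groups remain. The extraspecial case is then excluded by a consequence of the main theorem of \cite{RSF}. On the way, we extend to all rational groups the theorem of Heged\H{u}s \cite{Heg} that a solvable rational group has a normal Sylow $5$-subgroup (Proposition \ref{prop:normal5}).

The paper is organized as follows. Section \ref{sec:class} derives two conditions on a minimal counterexample, and Section \ref{sec:prelim} fixes notation and collects facts on simple groups. In Section \ref{sec:alt}, an entropy estimate excludes alternating factors of degree at least $11$. In Section \ref{sec:three}, we show that there are at most two nonabelian composition factors. Section \ref{sec:five} removes the prime $5$ from the solvable radical, and Section \ref{sec:final} finishes the proof of Theorem \ref{thm:main}.

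\section{The Class Equation of a Minimal Counterexample}\label{sec:class}

All groups are finite. \emph{Throughout, $G$ is a counterexample to the $S_3$-conjecture of least order.} Then $G$ and its quotients are rational, and $G$ is nonsolvable by \cite{Zhang,KLT}. Theorem \ref{thm:main} and Corollary \ref{cor:main} will follow once we reach a contradiction.

For a group $X$ and $x\in X$, write $c_X(x):=|\C_X(x)|$. If $N\lhd X$ and $\rho$ is the proportion of elements of $xN$ that are $X$-conjugate to $x$, then
\begin{equation}\label{eq:rho}
c_X(x)=c_{X/N}(xN)/\rho .
\end{equation}
Thus $c_X(x)\geq c_{X/N}(xN)$. Moreover, $c_X(x)$ is a multiple of the order of $xN$ and a divisor of $|N|\,c_{X/N}(xN)$. We use these three facts whenever we apply the next lemma.

\begin{lemma}\label{lem:sum}
Let $N\lhd G$ and let $Y$ be a normal subset of $G/N$. Let $\mathcal D$ be an infinite set of positive integers that contains $c_G(x)$ whenever $xN\in Y$. Then $|Y|/|G:N|<\sum_{m\in\mathcal D}1/m$.
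\end{lemma}

\begin{proof}
The left side is the sum of $1/c_G(x)$ over the classes of $G$ lying above $Y$. These finitely many numbers $c_G(x)$ are distinct.
\end{proof}

An integer is \emph{$p$-smooth} if it has no prime divisor larger than $p$. Let $T_p(b)$ be the sum of $1/m$ over the $p$-smooth integers $m\geq b$. Subtracting initial terms from $T_3(1)=3$, $T_5(1)=15/4$, and $T_7(1)=35/8$ gives
\[
\begin{array}{c|ccccccc}
b&8&9&12&16&18&24&32\\\hline
T_3(b)\leq&0.75&0.625&0.514&0.431&0.369&0.3125&0.234
\end{array}
\]
as well as
\[
T_5(12)<0.964,\quad T_5(36)<0.463,\quad T_7(12)<1.447,\quad T_7(32)<0.822,\quad T_7(36)<0.762 .
\]

The minimality of $G$ enters only through the following observation.

\begin{lemma}\label{lem:hall}
If $1\neq y\in G$ and $\langle y\rangle$ is a Hall subgroup of $\C_G(y)$, then $\C_G(y)=\langle y\rangle\times H$ with $H=1$ or $H\cong\sym_3$.
\end{lemma}

\begin{proof}
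The complement $H$ exists by the Schur--Zassenhaus theorem. For $h\in H$, we have $c_G(yh)=|\langle y\rangle|\,c_H(h)$. So if $c_H(h)=c_H(h')$, then $yh$ and $yh'$ are conjugate, necessarily by an element centralizing $y$. Hence $H$ has distinct class sizes, and $|H|<|G|$.
\end{proof}

\section{Notation and Preliminaries}\label{sec:prelim}

We name simple groups and their outer automorphisms as in \cite{Atlas}, and we identify a nonabelian simple group $S$ with its group of inner automorphisms. A \emph{coset of $S$} is a coset in $\Aut(S)$.

\subsection{Composition Factors}

\begin{theorem}[Feit--Seitz \cite{FS}, Guo--Liu--Xiong \cite{GLX}]\label{thm:factors}
A composition factor of a rational group is cyclic of order $2$, $3$, or $5$, an alternating group, or one of $U_4(2)$, $\Sp_6(2)$, $O_8^+(2)$, $L_3(4)$, $U_4(3)$. The only nonabelian simple groups that are themselves rational are $\Sp_6(2)$ and $O_8^+(2)$.
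\end{theorem}

We call $\alt_5$, $\alt_6$, and $U_4(2)$ \emph{small}. The other nonabelian groups in this list have order divisible by $7$, and we call them \emph{large}. In all cases, $\Out(S)$ is a $\{2,3\}$-group.

\begin{lemma}\label{lem:once}
If a prime $q\geq7$ divides $|G|$ exactly once, then $G$ has only one nonabelian composition factor.
\end{lemma}

\begin{proof}
Let $N:=\mathrm O_{q'}(G)$, so that $G/N$ is almost simple, and let $y\in G$ have order $q$. Suppose that $S^t$ is a nonabelian chief factor of $G$ within $N$. As $q\nmid|\Aut(S)|$, the element $y$ centralizes a copy of $S$ in $S^t$. By coprime action, $\C_N(y)$ is then nonsolvable, contrary to Lemma \ref{lem:hall}.
\end{proof}

\subsection{Cycles on Simple Factors}\label{sec:cycles}

Let $M\lhd X$ be a direct product of nonabelian simple groups, and let $x\in X$. We write $o$ for the order of $xM$, and $\ell_1,\dots,\ell_k$ for the lengths of the cycles of $x$ on the simple factors of $M$. The element $x^{\ell_i}$ induces an automorphism $\alpha_i$ of a factor $S$ in the $i$th cycle. Set $a(\alpha):=|\C_S(\alpha)|$ and $a_i:=a(\alpha_i)$. Then $|\C_M(x)|=a_1\cdots a_k$, so
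\begin{equation}\label{eq:cycles}
c_X(x)\geq o\,a_1\cdots a_k .
\end{equation}
Here $o$ is divisible by the product of $\ell_i$ and the order of $\alpha_i$ in $\Out(S)$. As $x$ runs over a coset of $M$, the $\alpha_i$ are independent and uniformly distributed in cosets of the corresponding simple groups.

Suppose that $X$ is rational and interchanges the two factors of its socle $M=S\times S$, where $S$ is alternating or $U_4(2)$. As $S$ is not rational, $X/M$ is a $2$-group of order at least $4$, and therefore
\begin{equation}\label{eq:four}
c_{X/M}(xM)\geq4\quad\text{for all }x\in X.
\end{equation}

For $g\in\sym_n$ with $m_j$ cycles of length $j$, we write $z(g):=c_{\sym_n}(g)=\prod_j j^{m_j}m_j!$. The permutations of this cycle type make up the proportion $2/z(g)$ of their coset of $\alt_n$.

\subsection{Centralizers in Almost Simple Groups}

The following facts are read from \cite{Atlas} and from the formula for $z$.

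\begin{lemma}\label{lem:data}
Let $S$ be a nonabelian group from Theorem \ref{thm:factors}, and let $\alpha\in\Aut(S)$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Let $S$ be small. Then $a(\alpha)\geq2$, with equality for just one $S$-class in $\sym_5\setminus\alt_5$ and one in $M_{10}\setminus\alt_6$. If $\alpha$ is inner, then $a(\alpha)\geq3$, with equality only for $S=\alt_5$.
\item Let $S$ be large. If $\alpha$ is inner, then $a(\alpha)\geq5$, except that $a(\alpha)=4$ for the elements of order $4$ in $\alt_7$. If $\alpha$ is outer and $S\neq L_3(4)$, then $a(\alpha)\geq4$, except that $a(\alpha)=3$ for the $6$-cycles in $\sym_7$.
\item For $S=L_3(4)$, the values of $a$ on the $S$-classes in each type of coset are as follows.
\[
\begin{array}{c|l@{\qquad}c|l}
1&5,5,7,7,9,16,16,16,64,20160&2_3&3,4,5,5,60\\
2_1&4,4,4,8,9,72&3&4,5,5,7,7,21,60\\
2_2&3,4,7,7,8,168&6&2,3,6
\end{array}
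\]
\item Let $S$ be large. No $\Aut(S)$-class makes up more than $3/4$ of a coset of $S$. The elements of odd order make up at most $0.8$ of a coset, and at most $0.55$ unless $S\in\{\alt_7,L_3(4),U_4(3)\}$. In these three groups the elements of order $7$ are not real, and every coset of odd order contains an element of order divisible by $7$.
\end{enumerate}
\end{lemma}

Rationality improves \eqref{eq:cycles} for some of the smallest values of $a$.

\begin{lemma}\label{lem:double}
In the notation of Section \ref{sec:cycles}, let $X$ be rational and let $x$ be a $\{2,3\}$-element. Suppose that $\alpha_1$ is inner with $(S,a_1)\in\{(\alt_5,3),(\alt_7,4),(L_3(4),9)\}$, or that $\alpha_1$ lies in a coset $2_2$ or $2_3$ of $L_3(4)$ and $a_1\in\{3,4\}$. Then $c_X(x)\geq2o\,a_1\cdots a_k$.
\end{lemma}

\begin{proof}
In each case, there is a prime $r\in\{5,7\}$ such that the elements of order $r$ are not rational in $S$ and the coset of $\alpha_1$ contains an element of order divisible by $r$. Let $M_1$ be the product of the factors in the first cycle. Then some $x'\in xM_1$ has $r$-part $y\neq1$. This $y$ lies in $M_1$ and has no trivial coordinate.

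By rationality, some $g\in X$ centralizes the $r'$-part of $x'$ and conjugates $y$ to a power of $y$ that is not $M$-conjugate to $y$. Then $g\notin M\langle x'\rangle=M\langle x\rangle$. Also, $g$ normalizes $M_1$ and the coset $xM_1$. The class of $\alpha_1$ is the only $S$-class in its coset with $a=a_1$, so $x^g$ is $M_1$-conjugate to $x$. Hence $M\C_X(x)$ properly contains $M\langle x\rangle$.
\end{proof}

\section{Alternating Groups of Large Degree}\label{sec:alt}

In this section, $p$ is the largest prime divisor of $|G|$, and we assume that $p\geq11$. For any group $X$, define
\[
h(X):=\frac1{|X|}\sum_{x\in X}\log c_X(x).
\]
This is the Shannon entropy of the class of a uniformly random element of $X$. For $N\lhd X$, the difference $h(X)-h(X/N)\geq0$ is the average, over the cosets of $N$, of the entropy of the class of a random element of the coset.

\begin{lemma}\label{lem:upper}
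Let $A:=\sum_{q\leq p}\frac{\log q}{q-1}$ and $B:=\prod_{q\leq p}\frac q{q-1}$, where $q$ runs over primes, and let $\gamma$ be Euler's constant. For every real $L\geq3$, we have
\[
h(G)\leq B(A-L)+\tfrac12L^2+(1+\gamma)L+0.08 .
\]
\end{lemma}

\begin{proof}
Summing over $p$-smooth $m$, we have $\sum1/m=B$ and $\sum(\log m)/m=AB$. Since the centralizer orders of $G$ are distinct and $p$-smooth,
\[
h(G)-L\leq\sum_{\substack{m\ p\text{-smooth}\\ \log m>L}}\frac{\log m-L}{m}\leq B(A-L)+\sum_{\log m\leq L}\frac{L-\log m}{m},
\]
where the last sum is over all positive integers in that range. By Euler--Maclaurin summation, it differs by less than $0.001$ from $\frac12L^2+\gamma L-\gamma_1$, where $\gamma_1=-0.0728\ldots$ is the first Stieltjes constant.
\end{proof}

For $n\geq11$, define the increasing function
\[
e(n):=\sum_{j\leq n-2}\frac{\log j}j+\frac{2\log n}n+0.416 .
\]

\begin{lemma}\label{lem:meanz}
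For $n\geq11$, the mean of $\log z$ on either coset of $\alt_n$ is at least $e(n)$.
\end{lemma}

\begin{proof}
On either coset, $\binom{m_j}i$ has mean $1/(j^ii!)$ whenever $ij\leq n-2$. The coset also contains either the $n$-cycles or the $(n-1)$-cycles. Thus $\sum_j m_j\log j$ has mean at least $e(n)-0.416$. The inequality $\log m!\geq\binom m2\log2-\binom m3\log\frac43$, applied to $m_1,m_2,m_3$, shows that $\sum_j\log m_j!$ has mean at least
\[
\left(\tfrac12+\tfrac18+\tfrac1{18}\right)\log2-\left(\tfrac16+\tfrac1{48}+\tfrac1{162}\right)\log\tfrac43>0.416 .\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:twolarge}
The group $G$ has at most two large composition factors.
\end{proposition}

\begin{proof}
Suppose that there are three or more. By Lemma \ref{lem:once}, at least two are alternating of degree at least $p$. Write $e:=e(p)\geq3.313$ and $e':=e-\log2$. We claim that
\begin{equation}\label{eq:lower}
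h(G)\geq\tfrac32e+0.54 .
\end{equation}

Let $M=S^t$ be a nonabelian minimal normal subgroup of a group $X$. On a fixed coset of $M$, the $X$-class of $x$ determines the multiset of the $\Aut(S)$-classes of $\alpha_1,\dots,\alpha_k$. Conditioning on $\alpha_2,\dots,\alpha_k$, we see that its entropy is at least that of the $\Aut(S)$-class of $\alpha_1$. If $S$ is large, Lemma \ref{lem:data}(d) therefore gives
\[
h(X)-h(X/M)\geq\tfrac34\log\tfrac43+\tfrac14\log4>0.56 .
\]
If $S=\alt_n$ with $n\geq p$, then Lemma \ref{lem:meanz} gives $h(X)-h(X/M)\geq e'$.

Now choose a chief factor $M=\alt_n^t$ of $G$ with $n\geq p$ and $t$ maximal, and identify $M$ with the socle of $X:=G/\C_G(M)$.

If $t=1$, then adding along a chief series yields $h(G)\geq2e'+0.56$.

If $t=2$, then \eqref{eq:rho} and \eqref{eq:four} give $c_X(x)\geq2z(\alpha_1)$ when $x$ interchanges the factors, and $c_X(x)\geq z(\alpha_1)z(\alpha_2)/2$ otherwise. Hence $h(X)\geq\frac32e$. A third large factor lies in $\C_G(M)$ and contributes a further $0.56$.

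If $t\geq3$, let $\Gamma$ be the transitive rational group induced on the factors. By \eqref{eq:cycles}, $h(X)$ is at least the mean of $ke'+\log o$. The elements of $\Gamma$ have one fixed point on average, and each nontrivial element has a further cycle. So $k$ has mean at least $2-1/|\Gamma|$, and $h(X)\geq\frac{15}8e'+\frac78\log2$ if $|\Gamma|\geq8$. Otherwise $\Gamma$ is $C_2\times C_2$, giving $h(X)\geq\frac52e'$, or $\sym_3$, giving $h(X)\geq\frac{11}6e'+\frac12\log2+\frac13\log3$.

Each of these bounds implies \eqref{eq:lower}. For $p\leq31$, we compare this with Lemma \ref{lem:upper} for $L=B-1-\gamma$:
\[
\begin{array}{c|cccc}
p&11&13&17,19&23,29,31\\\hline
\text{by \eqref{eq:lower}, }h(G)\geq&5.50&6.12&7.18&8.52\\
\text{by Lemma \ref{lem:upper}, }h(G)\leq&5.48&6.10&7.13&8.31
\end{array}
\]
Each column is a contradiction.

Finally, let $p\geq37$ and $\lambda:=\log p>3.6$. Rosser and Schoenfeld \cite{RS} show that $\sum_{q\leq x}\frac{\log q}q<\log x+E+\frac1{\log x}$ for $x\geq32$, where $E=-\gamma-\sum_q\frac{\log q}{q(q-1)}$. Hence $A<\lambda-\gamma+1/\lambda<\lambda-0.3$, and Lemma \ref{lem:upper} with $L=A$ gives
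\[
h(G)<\tfrac12\lambda^2+1.278\lambda-0.348 .
\]
On the other hand, $\sum_{j\leq p}\frac{\log j}j\geq\frac12\lambda^2+\gamma_1$ implies $e\geq\frac12\lambda^2+0.34$. So $h(G)\geq\frac34\lambda^2+1.05$ by \eqref{eq:lower}. These bounds are incompatible for $\lambda\geq3.6$.
\end{proof}

\begin{proposition}\label{prop:seven}
The assumption $p\geq11$ is untenable. That is, $|G|$ is $7$-smooth.
\end{proposition}

\begin{proof}
Let $N$ be the largest normal $\{2,3,5\}$-subgroup of $G$. By Proposition \ref{prop:twolarge} and Lemma \ref{lem:once}, the socle of $G/N$ is $\alt_n$ or $\alt_m\times\alt_n$, with $p\leq m\leq n$. Let $y_1$ be a $p$-cycle in $\alt_m$ in the second case, and let $y_1=1$ in the first.

Suppose that $n\neq14$. Then there is a prime $r$ with $7\leq r<p$ and $n/2<r\leq n-4$. Indeed, we take $r=7$ for $n\leq13$ and $r=11$ for $n\in\{15,16\}$. For $n\geq17$, the interval $(n/2,n]$ contains at least three primes \cite{Ram}, and we take the smallest. Let $y_2\in\alt_n$ be an $r$-cycle, and lift $y_1y_2$ to an element $y\in G$ of the same order. By coprimality, $\C_G(y)$ maps onto $\C_{G/N}(y_1y_2)$. As $m-p\leq n-r<r$, the subgroup $\langle y\rangle$ is a Hall subgroup of $\C_G(y)$. But $\C_G(y)$ involves $\alt_{n-r}\geq\alt_4$, contradicting Lemma \ref{lem:hall}.

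So $n=14$. Let $d\in\{1,13\}$ be the order of $y_1$. An element $g$ of cycle type $(9,5)$ is not rational in $\alt_{14}$, while $y_1g$ is rational in $G/N$. Hence $\C_{G/N}(y_1)=\langle y_1\rangle\times\sym_{14}$. Consider the classes of the elements $y_1g$, where $g\in\sym_{14}$ and $z(g)$ is $5$-smooth and at least $36$. Each centralizer order in $G$ above these classes is $d$ times a $5$-smooth number that is at least $36$. Lemma \ref{lem:sum} now gives $\sum1/z(g)<T_5(36)$, with the sum taken over these cycle types.

The proportion of $g\in\sym_{14}$ with no cycle of length $7$, $11$, $13$, or $14$ is $1-\frac17+\frac1{98}-\frac1{11}-\frac1{13}-\frac1{14}>0.628$. The proportion with some $m_j\geq7$ is less than $0.001$. The only types with $5$-smooth $z(g)<36$ are $(12,2)$, $(12,1,1)$, and $(10,3,1)$. So the sum exceeds $0.627-\frac2{24}-\frac1{30}>0.51$, a contradiction.
\end{proof}

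\section{The Number of Nonabelian Composition Factors}\label{sec:three}

From now on, $R$ is the solvable radical of $G$ and $\bar G:=G/R$.

\begin{proposition}\label{prop:two}
The socle of $\bar G$ is simple, a product of two small groups, or a product of two large groups. In particular, the quotient of $\bar G$ by its socle is a $\{2,3\}$-group.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:once}, it suffices to show that the socle $M$ has at most two simple factors. Assume that it has $t\geq3$. We use \eqref{eq:cycles} and Lemma \ref{lem:data}(a)--(c) throughout.

First let $7\nmid|G|$. As $T_5(12)<1$, some $x\in G$ has $c_G(x)\leq10$. We have $o\,a_1\cdots a_k\geq16$ if $k\geq3$. If $k=2$, some cycle has length at least $2$, and $o\,a_1a_2\geq12$. If $k=1$, then $o\,a_1\geq12$ unless $t=3$, $\alpha_1$ is inner, and $(S,a_1)=(\alt_5,3)$. So $c_G(x)=9$, contrary to Lemma \ref{lem:double}.

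Hence $7$ divides $|G|$, and so does $49$ by Lemma \ref{lem:once}. We consider the orbits of $G$ on the factors of $M$. In (i) and (ii), we work in the quotient $X$ of $G$ whose socle $M_0$ is the product of the factors in the given orbit.

\smallskip
(i) \emph{Suppose that an orbit has length $u\geq7$, or consists of $u\geq4$ large factors.} If $k\geq2$, the possible cycle lengths give $o\,a_1\cdots a_k\geq32$. For $k=2$, the extreme cases are two $2$-cycles on large factors with inner $\alpha_i$, giving $2\cdot4\cdot4$, and two $4$-cycles on small factors with outer $\alpha_i$, giving $8\cdot2\cdot2$. If $k=1$, then $c_G(x)$ is a multiple of $u$ and is at least $20$, because Lemma \ref{lem:double} excludes $16$. Lemma \ref{lem:sum} gives the contradiction
\[
1<\tfrac1{20}+\tfrac1{24}+\tfrac1{28}+T_7(32)<0.95 .
\]

(ii) \emph{Suppose that an orbit consists of three large factors $S$.} By rationality, $X$ induces $\sym_3$ on them. If $k\geq2$, then $c_G(x)\geq24$. If $k=1$, then $c_G(x)$ is a multiple of $3$, and it exceeds $12$ by Lemma \ref{lem:double}. By Lemma \ref{lem:sum}, the proportion of elements of even order in $X$ is less than $\frac1{18}+\frac12T_7(12)<0.78$.

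We obtain a contradiction by showing that the proportion of elements of odd order is less than $0.22$. If $S\notin\{\alt_7,L_3(4),U_4(3)\}$, it is at most $\frac13(0.55)+\frac16(0.55)^3<0.22$ by Lemma \ref{lem:data}(d). For the other three groups, let $xM_0$ have odd order and induce a $3$-cycle. By Lemma \ref{lem:data}(d), we may take $x$ to be a $3$-element centralizing some $y\in M_0$ of order $7$. By rationality, a $2$-element of $\C_X(x)$ inverts $y$, and it lies outside $M_0$. So $xM_0$ commutes with an involution of $X/M_0$, which must fix all three factors. Multiplying by such involutions shows that at most half of the elements of $X/M_0$ inducing a $3$-cycle have odd order. The proportion in question is thus at most $\frac16(0.8)+\frac16(0.8)^3<0.22$.

\smallskip
(iii) \emph{Suppose that neither case occurs.} Then $7\nmid|\bar G/M|$, so $M$ has at least two large factors. We can choose two that are both normal or form an orbit. If $x$ normalizes both, then $k\geq3$ and $c_G(x)\geq36$. If $x$ interchanges them, then $c_G(x)$ is even, and $o\,a_1\cdots a_k\geq20$ unless this product is $2\cdot4\cdot2$. In that case, Lemma \ref{lem:double} excludes $c_G(x)\in\{16,18\}$. Therefore
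\[
1<\tfrac1{20}+\tfrac1{24}+\tfrac1{28}+\tfrac1{30}+\tfrac1{32}+T_7(36)<0.96,
\]
the final contradiction.
\end{proof}

\section{Extensions and Rationality for the Prime $5$}\label{sec:five}

The aim of this section is to show that $R$ is a $\{2,3\}$-group. We write $\F:=\F_5$.

\subsection{Transporting Rationality}

The next lemma is immediate from the uniqueness in the Clifford and Gallagher correspondences \cite[(6.11), (6.17)]{Isaacs}.

\begin{lemma}\label{lem:clifford}
Let $N\lhd X$, and let $\sigma$ be a Galois automorphism fixing $\theta\in\Irr(N)$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\psi\in\Irr(X_\theta\mid\theta)$ and $\sigma$ fixes $\psi^X$, then $\sigma$ fixes $\psi$.
\item If $\hat\theta$ is an extension of $\theta$ to $X_\theta$, $\beta\in\Irr(X_\theta/N)$, and $\sigma$ fixes $\hat\theta$ and $\hat\theta\beta$, then $\sigma$ fixes $\beta$.
\end{enumerate}
\end{lemma}

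The following is a case of a theorem of Schaeffer Fry \cite{SF19}. We deduce it from \cite{RSF}.

\begin{lemma}\label{lem:selfnorm}
A Sylow $2$-subgroup $P$ of a rational group $X$ is self-normalizing.
\end{lemma}

\begin{proof}
Let $\sigma$ square the roots of unity of odd order and fix those of $2$-power order. By the McKay--Navarro conjecture for the prime $2$, proved in \cite{RSF}, there is a $\sigma$-equivariant bijection between the odd-degree irreducible characters of $X$ and those of $\N_X(P)$. So $\sigma$ fixes every linear character of $\N_X(P)/P$. This group of odd order is then perfect, hence trivial.
\end{proof}

We also need an observation going back to Gow \cite{Gow}.

\begin{lemma}\label{lem:symplectic}
Let $V$ be an irreducible $\F X$-module. Suppose that the absolutely irreducible constituents of $V$ have rational Brauer characters, and that every $v\in V$ is $X$-conjugate to $2v$. Then $V$ is absolutely irreducible and has an invariant symplectic form.
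\end{lemma}

\begin{proof}
A constituent has its traces in $\F$, so it is realized over $\F$. Thus $V$ is absolutely irreducible and self-dual. An invariant nondegenerate form satisfies $(v,v)=(2v,2v)=4(v,v)$, so it is alternating.
\end{proof}

\begin{proposition}\label{prop:normal5}
The solvable radical of any rational group has a normal Sylow $5$-subgroup.
\end{proposition}

\begin{proof}
Let $Y$ be a counterexample of least order. Let $Q$ be a Sylow $5$-subgroup of its radical, and let $U$ be a minimal normal subgroup of $Y$ inside the radical. Then $UQ\lhd Y$, the group $U$ is a $q$-group for a prime $q\neq5$, and $\C_U(Q)=1$. The Frattini argument gives $Y=U\rtimes\N_Y(Q)$. So $Y$ has a quotient $U\rtimes X$, where $X$ is faithful and irreducible on $U$ and has a minimal normal $5$-subgroup $V$. By Lemma \ref{lem:symplectic}, $X$ preserves a symplectic form on $V$.

Take $\theta\neq1$ in an irreducible $V$-submodule of $\Irr(U)$. Then $V_\theta$ is a hyperplane of $V$, so its radical $V_\theta^\perp$ is a normal subgroup of $X_\theta$ of order $5$. The extension of $\theta$ to $U\rtimes X_\theta$ that is trivial on $X_\theta$ has values in $\Q(\zeta_q)$. As $U\rtimes X$ is rational, Lemma \ref{lem:clifford} shows that all characters of $X_\theta$ have values in $\Q(\zeta_q)$. The four generators of $V_\theta^\perp$ are therefore conjugate in $X_\theta$. But then $X_\theta$ has a linear character of order $4$, although $\sqrt{-1}\notin\Q(\zeta_q)$.
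\end{proof}

\subsection{Linear Groups with Distinct Orbit Lengths}

Let $V\neq0$ be an $\F$-space and let $K\leq\operatorname{GL}(V)$ be irreducible. Write $Z:=K\cap\{\pm1\}$, and let $\varepsilon$ be the faithful linear character of $Z$. We call $(K,V)$ \emph{admissible} if $K$ is isomorphic to a section of $G$ and
\begin{enumerate}[label=(A\arabic*)]
\item every character in $\Irr(K\mid\varepsilon)$ is rational-valued;
\item the orbits of $K$ on $V\setminus\{0\}$ have pairwise distinct lengths.
\end{enumerate}

\begin{proposition}\label{prop:admissible}
There is no admissible pair.
\end{proposition}

\begin{proof}
Let $(K,V)$ be admissible with $\dim V$ minimal. By (A2), nonzero vectors with the same stabilizer are conjugate. The irreducible Brauer characters over $\varepsilon$ are integral combinations of the restrictions of the ordinary ones, so they are rational by (A1). Thus $V$ is symplectic by Lemma \ref{lem:symplectic}. We write $*$ for the adjoint map.

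Call $W$ a \emph{block} if it is a summand in a direct decomposition of $V$ whose summands are permuted by $K$. Its stabilizer $T$ then acts irreducibly on $W$. This action satisfies (A2), since the $K$-orbit of a nonzero $w\in W$ is $|K:T|$ times as long as its $T$-orbit.

\smallskip
\emph{Step 1. Let $W$ be a nondegenerate block with stabilizer $T$. Let $E\subseteq\End(W)$ be a unital subalgebra, stable under $T$ and $*$, which is a field or is $\F\times\F$. Then $*$ is trivial on $E$.}

Suppose not. Passing to a subfield, we may assume that $d:=\dim_\F E$ is a power of $2$. Then each of the $5^{d/2}-1$ nonzero elements $s$ with $s^*=-s$ generates $E$. The symplectic form on $W$ is the trace of a skew-hermitian $E$-valued form $f$. If $g\in T$ induces $\tau$ on $E$, then $f(gv,gw)=\tau(f(v,w))$.

Choose $v$ with $f(v,v)\neq0$. As $\mu$ runs over $E^\times$, the value $f(\mu v,\mu v)$ runs over all the elements $s$ above. An element of $T$ fixing $\mu v$ is therefore $E$-linear, so all the vectors $\mu v$ have the same stabilizer. Hence they are conjugate. This is impossible, since $|\Aut(E)|=d<5^{d/2}-1$.

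It follows that for $N\lhd K$, each homogeneous component $W$ of $V|_N$ is nondegenerate. Otherwise, Step 1 would apply to the sum of $W$ and its dual component, with $E$ spanned by the two projections. Moreover, $*$ is trivial on the center of the image of $\F N$ in $\End(W)$.

\smallskip
\emph{Step 2. Every abelian normal subgroup $A$ of $K$ lies in $Z$.}

We may assume that $Z\leq A$. By Step 1, $A$ acts on a homogeneous component $W$ through a character $\theta$ with values $\pm1$. Let $K_1$ be the group induced on $W$ by $K_\theta$. A character of $K_1$ to which (A1) refers inflates to a character in $\Irr(K_\theta\mid\theta)$, and is rational by Lemma \ref{lem:clifford}(a). So $(K_1,W)$ is admissible. Hence $W=V$ and $A=Z$.

By P.~Hall's theorem on groups all of whose characteristic abelian subgroups are cyclic \cite[III.13.10]{Huppert}, the Fitting subgroup $F$ of $K$ is now either $Z$ or an extraspecial $2$-group with center $Z$.

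\smallskip
\emph{Step 3. Let $W$ be a homogeneous component for the generalized Fitting subgroup $N$ of $K$. Then $N$ is irreducible on $W$, and exactly one group among $F$ and the components of $K$ acts nonscalarly on $W$.}

Let $T$ be the stabilizer of $W$, and let the field $E$ be the center of the image of $\F N$. By Step 1, the form on $W$ is the trace of a symplectic $E$-bilinear form $f$. The $E$-spans of $F$ and of the components, together with $\End_N(W)$, are commuting $*$-stable central simple $E$-algebras, and they generate $\End_E(W)$. Omitting those equal to $E$, we obtain
\[
W=W_1\otimes_E\dots\otimes_EW_s,\qquad \dim_EW_i\geq2,
\]
where $f$ is a product of symmetric or alternating forms. The group $T$ acts semilinearly and permutes the factors. Since $K\neq Z$, we have $s\geq1$, and we must show that $s=1$.

No $W_i$ is an orthogonal plane. Such a factor could not belong to a component, so it would be $T$-stable. Its skew endomorphisms would generate over $E$ a quadratic field extension or $E\times E$, on which $*$ is nontrivial. This contradicts Step 1, applied in the second case to the span of the idempotents. So every $W_i$ contains a hyperbolic pair $e_i,e_i'$. Set $e:=\bigotimes e_i$ and $e':=\bigotimes e_i'$, so that $f(e,e')=1$.

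Assume that $s\geq2$, and let $v_\mu:=e+\mu e'$ for $\mu\in E^\times$. This is the only expression of $v_\mu$ as a sum of two pure tensors with isotropic factors. For $s\geq3$ it is even the only expression as a sum of two pure tensors. For $s=2$, one factor is orthogonal, and a hyperbolic plane in it has just two isotropic lines.

Hence, if $g\in T$ induces $\tau$ on $E$ and $gv_\mu=v_\nu$, then $g$ maps $\{e,\mu e'\}$ to $\{e,\nu e'\}$. So $\tau(\mu)=\pm\nu$, with the minus sign exactly when the order is reversed. If $\mu^2$ generates $E$, the stabilizer of $v_\mu$ therefore consists of the $E$-linear elements of $T$ fixing $e$ and $e'$. All these $v_\mu$ are then conjugate, so all nonzero squares generating $E$ are Galois conjugate. But there are more than $[E:\F]$ such squares.

\smallskip
\emph{Step 4. We have $F=Z$.}

Otherwise $F$ is extraspecial. By Step 3, $K$ has no components and $V|_F$ is irreducible. As $V$ is symplectic, $F$ has minus type. The faithful character $\theta\in\Irr(F)$ extends to the preimage of every Sylow subgroup of $K/F$: for odd primes by coprimality, and for the prime $2$ by lifting $V$ to characteristic zero. So $\theta$ extends to $K$ by \cite[(11.31)]{Isaacs}. By (A1) and Lemma \ref{lem:clifford}(b), the group $K/F$ is rational.

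The quadratic space $F/Z$ has an odd number of maximal totally singular subspaces, so a Sylow $2$-subgroup $P$ of $K/F$ fixes one of them. Write its preimage as $Z\times A$. Then $U:=\C_V(A)$ is a symplectic plane, on which $\C_F(A)/A\cong Q_8$ acts faithfully. The group induced on $U$ by $\N_K(A)$ normalizes this $Q_8$ in $\SL_2(5)$. It is thus $Q_8$ or $\SL_2(3)$, and is semiregular on $U\setminus\{0\}$.

Each nonzero $u\in U$ has stabilizer $A$ in $F$. So an element of $K$ taking one such vector to another normalizes $A$. It follows that the $24$ nonzero vectors of $U$ have the same stabilizer in $K$, and are then conjugate under $\N_K(A)$. Hence $\N_K(A)$ induces $\SL_2(3)$.

The stabilizer of $ZA/Z$ in $K/F$ is $F\N_K(A)/F\cong\N_K(A)/\C_F(A)$. It contains $P$ and has a quotient of order $3$. By the Frattini argument, $P$ is not self-normalizing, contradicting Lemma \ref{lem:selfnorm}.

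\smallskip
\emph{Step 5. The group $K$ has only one component.}

Let $L_1,\dots,L_t$ be the components, and assume that $t>1$. By Step 3, $V$ is the direct sum of the blocks $V_i:=[V,L_i]$, and $L_j$ is trivial on $V_i$ for $j\neq i$. In particular, $-1\notin L_j$, so $L_j$ is simple. Let $T:=\N_K(L_1)$, and let $\psi\in\Irr(T\mid\varepsilon)$ be trivial on $L_2\cdots L_t$. We claim that $\psi$ is rational.

If $\psi$ is nontrivial on $L_1$, then $\psi^K$ is irreducible by Clifford theory, hence rational. Also, $\psi$ is the only constituent of $(\psi^K)_T$ that is trivial on $L_2\cdots L_t$. So $\psi$ is rational.

Now let $\psi$ be trivial on $L_1$. By \cite[Lemma 4.1]{HSTV}, every nonabelian simple group has a nontrivial irreducible character with a rational extension to its automorphism group. Let $\xi$ be the pullback of such an extension along $T\to\Aut(L_1)$. The previous case applies to $\xi\psi$, and Lemma \ref{lem:clifford}(b) proves the claim.

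The group induced by $T$ on $V_1$ thus gives a smaller admissible pair, a contradiction.

\smallskip
\emph{Step 6. The quasisimple case.}

Now $K$ has a single component $L$, with $\mathrm Z(L)\leq Z$, and $K/Z$ is almost simple with socle $S:=L/\mathrm Z(L)$. By Step 3, $L$ has a faithful absolutely irreducible symplectic module in characteristic $5$. By Theorem \ref{thm:factors} and Proposition \ref{prop:seven}, $S$ is a section of $\alt_{10}$, $O_8^+(2)$, or $U_4(3)$. So $S$ is one of
\[
\alt_5,\dots,\alt_{10},\ L_2(7),\ L_2(8),\ U_3(3),\ U_4(2),\ \Sp_6(2),\ O_8^+(2),\ L_3(4),\ U_4(3).
\]

In odd characteristic, a self-dual absolutely irreducible module occurs with odd multiplicity in some real irreducible ordinary character, and has the same Frobenius--Schur type as that character \cite{Tho86,Wil}. So $L$ has an ordinary character of indicator $-1$. This excludes $L=\alt_n$, $L_2(7)$, $L_2(8)$, $U_4(2)$, $\Sp_6(2)$, $O_8^+(2)$, and $2.O_8^+(2)$.

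For $L=2.\alt_n$, $2.L_2(7)$, $2.U_4(2)$, and $2.\Sp_6(2)$, the tables in \cite{Atlas} show that each possible $K$, in either isoclinism type, has an irrational faithful character. (The group $2.\alt_6$ does not extend to a double cover of $M_{10}$.) This contradicts (A1). If $L=U_3(3)$, then $K/L$ is abelian, so $\varepsilon$ extends to a linear character of $K$. By (A1), $K$ is then rational, contrary to Theorem \ref{thm:factors}.

Finally, the orbit lengths on $V\setminus\{0\}$ are distinct divisors of $|K|$, so $|V|<T_7(1)|K|\leq\frac{35}4|\Aut(S)|$. This gives $\dim V<10$ for $S=L_3(4)$ and $\dim V<12$ for $S=U_4(3)$. However, nontrivial representations of $S$ and $2.S$ in characteristic $5$ have degree at least $10$ and $20$, respectively \cite{ModAtlas}.
\end{proof}

\begin{proposition}\label{prop:radical}
The solvable radical $R$ of $G$ is a $\{2,3\}$-group.
\end{proposition}

\begin{proof}
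Otherwise $5$ divides $|R|$ by Theorem \ref{thm:factors}. By Proposition \ref{prop:normal5}, $G$ has a minimal normal $5$-subgroup $V$. Then $(G/\C_G(V),V)$ is admissible, contrary to Proposition \ref{prop:admissible}.
\end{proof}

\section{Small Centralizers and the Proof of Theorem \ref{thm:main}}\label{sec:final}

Call an element of $\bar G$ \emph{plain} if its centralizer is a $\{2,3\}$-group. Similarly, call $\alpha\in\Aut(S)$ plain if $a(\alpha)$ is $3$-smooth. By Proposition \ref{prop:two}, $x\in\bar G$ is plain if and only if all its $\alpha_i$ are. Let $w(b)$ be the proportion of elements of $\bar G$ that are plain with centralizer order at least $b$. Proposition \ref{prop:radical} and Lemma \ref{lem:sum} give
\begin{equation}\label{eq:test}
w(b)<T_3(b)\quad\text{for every }b.
\end{equation}

\subsection{Two Simple Factors}

Suppose that the socle of $\bar G$ is $M=S_1\times S_2$, and let $G_0:=\N_{\bar G}(S_1)$. We distinguish three cases:
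\begin{enumerate}[label=(\Roman*)]
\item both factors are small;
\item both are large, and neither is $\alt_{10}$ or $O_8^+(2)$;
\item both are large, and one is $\alt_{10}$ or $O_8^+(2)$.
\end{enumerate}

\begin{lemma}\label{lem:plain}
The proportion of plain elements in $G_0$ is at least $0.58$, $0.387$, and $0.24$ in cases \textup{(I)}, \textup{(II)}, and \textup{(III)}, respectively.
\end{lemma}

\begin{proof}
Consider (I) and (II). Let $r\in\{5,7\}$ divide $|S_i|$, and let $y\in S_i$ have order $r$. Then $\langle y\rangle$ is a Sylow subgroup of $S_i$, and by rationality all elements of order $r$ in $S_i$ are $G_0$-conjugate. For a coset of $M$ in $G_0$, let $s_{i,r}$ be the proportion of its elements for which $r$ divides the order of $\alpha_i$. Counting these by their $r$-parts shows that $s_{i,r}$ has mean $1/r$, and is a multiple of the characteristic function of the subgroup $M\C_{G_0}(y)/M$.

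Characteristic functions of subgroups are nonnegatively correlated, because $|X:H\cap H'|\leq|X:H||X:H'|$. Also, $\Aut(S_i)$ has no element of order $35$. So $\alpha_1$ and $\alpha_2$ are both $\{2,3\}$-elements with probability at least $(4/5)^2$ in (I), and at least $(23/35)^2$ in (II).

In an almost simple group with socle $S_i$ in which the elements of orders $5$ and $7$ are rational, the proportion of $\{2,3\}$-elements that are not plain is at most $0.026$ in (I) and $0.022$ in (II), by \cite{Atlas}. (The extreme cases are $\Aut(\alt_6)$ and $L_3(4).6$.) Subtracting twice these amounts gives the first two bounds.

The proportion of plain elements is at least $0.49$ in each coset of $O_8^+(2)$. It is at least $0.69$ in $\alt_{10}$ and $0.45$ in $\sym_{10}\setminus\alt_{10}$. For the remaining large groups, the above shows that $\alpha_i$ is plain with probability at least $0.63$. So in (III) the proportion is at least $\min(0.49^2,\ 0.45\cdot0.57)>0.24$.
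\end{proof}

\begin{proposition}\label{prop:almostsimple}
The group $\bar G$ is almost simple.
\end{proposition}

\begin{proof}
Suppose not, and write $c:=c_{\bar G}$. We contradict \eqref{eq:test} in each case.

\smallskip
(I) By Lemmas \ref{lem:data} and \ref{lem:double}, a plain $x\in G_0$ has $c(x)\geq12$ unless $a_1=a_2=2$. In the latter case, $c(x)=4c_{\bar G/M}(xM)$ by \eqref{eq:rho}. As $\bar G/M$ is a $2$-group, this is at least $16$ unless $|\bar G/M|=2$. By \eqref{eq:four}, and since $M_{10}$ is not rational, the only exception is the subgroup $\bar G=(\alt_5\times\alt_5).2$ of $\sym_5\times\sym_5$ consisting of pairs of equal parity. For this group,
\[
w(12)=\tfrac12\cdot\tfrac34+\tfrac12\left(\tfrac7{12}\right)^2>0.54>T_3(12).
\]

In the other cases with $G_0=\bar G$, we have $w(12)\geq0.58$. If $G_0<\bar G$, consider a coset of $M$ outside $G_0$. If $\alpha_1$ is inner, then at least $7/12$ of the coset is plain, and each plain class fills at most a third of it. So these elements have $c(x)\geq12$ by \eqref{eq:four}. If $\alpha_1$ is outer, then $o\geq4$, and at least half of the coset is plain with $a_1\geq3$. Hence $w(12)\geq\frac12(0.58)+\frac14>T_3(12)$.

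\smallskip
(II) By Lemmas \ref{lem:data} and \ref{lem:double}, every plain $x\in G_0$ has $c(x)\geq18$. If $G_0=\bar G$, then $w(18)\geq0.387>T_3(18)$.

So let $G_0<\bar G$ and $S:=S_1\cong S_2$. Now every plain $x\in G_0$ has $c(x)\geq24$. Indeed, only $a_1=a_2=3$ needs attention. For $L_3(4)$ it is covered by Lemma \ref{lem:double}, and for $\alt_7$ we get $c(x)\geq4\cdot9$ from \eqref{eq:rho} and \eqref{eq:four}.

In each coset of $M$ outside $G_0$, at least a quarter of the elements are plain with $c(x)\geq24$:
\begin{itemize}
\item For $S=\alt_n$, we have $c(x)\geq2z(\alpha_1)$. The plain types with $z<12$ are $(4,2,1)$, $(6,1)$, $(8)$, $(9)$, and $(8,1)$. The other plain types fill at least $19/72$ of each coset.
\item For $\Sp_6(2)$ and $U_4(3)$, this follows from $c(x)\geq o\,a_1$ and \cite{Atlas}.
\item For $L_3(4)$, it follows from \eqref{eq:cycles}, Lemma \ref{lem:data}(c), and Lemma \ref{lem:double}.
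\end{itemize}
Therefore $w(24)\geq\frac12(0.387)+\frac18>T_3(24)$.

\smallskip
(III) A plain automorphism of $\alt_{10}$ or $O_8^+(2)$ has $a\geq8$, except that $a\geq4$ in the triality cosets. So every plain $x\in G_0$ has $c(x)\geq32$. Suppose that $G_0<\bar G$. As in (II), at least a quarter of each coset outside $G_0$ is plain with $c(x)\geq32$. For $\alt_{10}$, the only plain type with $z<16$ is $(9,1)$, and for $O_8^+(2)$ the bound $c(x)\geq o\,a_1$ suffices. Whether or not $G_0=\bar G$, we obtain $w(32)\geq0.24>T_3(32)$.
\end{proof}

\subsection{One Simple Factor}

\begin{proposition}\label{prop:symmetric}
We have $\bar G\cong\sym_n$ with $n\in\{5,6,7\}$.
\end{proposition}

\begin{proof}
The group $\bar G$ is rational and almost simple, and $|\bar G|$ is $7$-smooth. By Theorem \ref{thm:factors} and \cite{Atlas}, it is $\sym_5$, $\sym_6$, $\sym_7$, $\sym_9$, $\Aut(\alt_6)$, $L_3(4).2_1$, or one of the groups in the following table.
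\[
\begin{array}{l|c|c|c}
\bar G&b&w(b)\geq&T_3(b)\leq\\\hline
U_4(2).2&8&0.79&0.75\\
\Sp_6(2)&9&0.65&0.625\\
\sym_8,\quad L_3(4).2^2,\quad \Aut(L_3(4))&12&0.52&0.514\\
U_4(3).Y\ \text{ with $Y$ noncyclic}&12&0.52&0.514\\
\sym_{10}&16&0.46&0.431\\
O_8^+(2),\quad O_8^+(2).2,\quad O_8^+(2).\sym_3&16&0.49&0.431
\end{array}
\]
The bounds for $w(b)$ are sums of reciprocals of centralizer orders. For example, for $\sym_8$ we have $w(12)=\frac{23}{35}-\frac1{8!}-\frac1{1440}-\frac1{360}-\frac18>0.528$. Every row contradicts \eqref{eq:test}.

In $\Aut(\alt_6)$, half of the elements have order divisible by $4$, and they are plain with centralizer order at least $8$. The reciprocals of the $3$-smooth multiples of $4$ from $8$ onward also sum to $1/2$. In $L_3(4).2_1$, the elements of order $8$ are plain and make up $3/8$ of the group, and the reciprocals of the $3$-smooth multiples of $8$ sum to $3/8$. Both cases contradict the strict inequality in Lemma \ref{lem:sum}.

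If $\bar G=\sym_9$ and $y\in G$ has order $5$, then $\C_G(y)$ maps onto $C_5\times\sym_4$. This contradicts Lemma \ref{lem:hall}.
\end{proof}

\begin{lemma}\label{lem:six}
There is an element $x\in G$ of order $6$ with $\C_R(x)=1$.
\end{lemma}

\begin{proof}
It suffices to find $x$ such that $c_G(x)=6$ and $xR$ has order $6$.

If $n=7$, the elements of $\bar G$ of order divisible by $6$ are plain and make up $3/8$ of the group. The reciprocals of the $3$-smooth multiples of $6$ from $12$ onward sum to only $1/3$, so Lemma \ref{lem:sum} provides $x$.

If $n\in\{5,6\}$, then $w(1)>0.79>T_3(8)$. So there is some $x$ with $xR$ plain and $c_G(x)\in\{4,6\}$. For $n=6$, this forces $xR$ to have order $6$. For $n=5$, we must also consider the orders $3$ and $4$.

Suppose that $xR$ has order $3$. By \eqref{eq:rho}, all elements of $xR$ are conjugate, so $x$ is a $3$-element. Then $\C_G(x)$ is cyclic of order $6$, and a generator has the same centralizer as $x$. This is impossible.

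Suppose that $xR$ has order $4$. Then $\C_R(x)=1$, so $R$ has odd order and is a $3$-group. The centralizer orders above the class of elements of order $6$ in $\sym_5$ are now distinct numbers of the form $2\cdot3^j$, whose reciprocals sum to $1/6$. So there is only one, and it equals $6$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}]
Let $x$ be as in Lemma \ref{lem:six}. Then $x$ acts without nontrivial fixed points on every $G$-invariant section of $R$. Let $y\in G$ have order $5$ if $n\in\{5,6\}$, and order $7$ if $n=7$. As $\langle yR\rangle$ is self-centralizing in $\sym_n$, Lemma \ref{lem:hall} shows that $\C_R(y)$ is trivial or isomorphic to $\sym_3$.

Suppose that $G$ has a chief factor $W$ of $3$-power order within $R$. If $\C_W(x^3)$ were nontrivial, the $3$-element $x^2$ would have a nontrivial fixed point on it. So $x^3$ inverts $W$, and the normal subgroup $[G,x^3]$ centralizes $W$. This subgroup maps onto $\alt_n$, and hence contains $y$. By coprime action, $\C_R(y)$ covers $W$. Thus $\C_R(y)\cong\sym_3$, the factor $W$ has order $3$, and $R$ acts nontrivially on $W$. But then $R/\C_R(W)$ has order $2$ and is centralized by $x$, a contradiction.

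Therefore $R$ is a $2$-group. Now $\sym_n$ has two classes of elements of order divisible by $3$ with the same centralizer order $z$:
\[
\begin{array}{c|c|c}
n&\text{cycle types}&z\\\hline
5&(3,2),\ (3,1,1)&6\\
6&(6),\ (3,2,1)&6\\
7&(4,3),\ (3,2,1,1)&12
\end{array}
\]
The centralizer orders of the classes of $G$ above either of these are distinct numbers of the form $3\cdot2^j$, whose reciprocals sum to $1/z$. By the uniqueness of finite binary expansions, exactly one class of $G$ lies above each, and it has centralizer order $z$. So $G$ has two classes of the same size, and no counterexample exists.
\end{proof}

\end{document}
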